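# Fooling polytopes with exponentially small error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a pseudorandom generator that δ-fools intersections of m arbitrary halfspaces over {±1}ⁿ with seed length m^ε·polylog(n/δ), for every fixed ε > 0. Earlier generators needed a seed at least linear in m or polynomial in 1/δ. In Gaussian space we obtain seed length polylog(m/δ)·log n, from an invariance principle with exponentially small error. The method also shows that inner product needs OR∘AND∘THR circuits of superpolynomial size, and OR∘AND∘MAJ circuits of size $2^{n^{\Omega(1)}}$. All of these results rest on a higher-order anticoncentration theorem: at almost every point of a polytope, only a few independent constraints are nearly tight.

## 1. Introduction

An *m-polytope* is a set
$$K=\{x: s_j(x)\ge0\text{ for all }j\in[m]\},\qquad s_j(x)=\theta_j-w_j\cdot x .$$
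It has *weight W* if all entries of the $w_j$ are integers of magnitude at most W. We write μ for the uniform measure on {±1}ⁿ and γ for the standard Gaussian measure. A generator *δ-fools* K if its output lies in K with probability within δ of the measure of K. Throughout, n, m ≥ 2, δ ≤ 1/2, and log is to base 2.

### Previous work

Harsha, Klivans and Meka [HKM] proved an invariance principle for regular polytopes and used it to fool them with a seed polylogarithmic in m. They asked how to handle arbitrary polytopes. The main known seed lengths are as follows; see [QYZZ] for a recent account.

| Reference | Setting | Seed length |
|---|---|---|
| [HKM] | cube (regular); Gaussian | poly(log m, 1/δ)·log n |
| [GOWZ] | cube | O((m log(m/δ) + log n)·log(m/δ)) |
| [ST] | cube (weight W) | poly(log n, log m, W, 1/δ) |
| [OST] | cube | poly(log m, 1/δ)·log n |
| [CDS] | Gaussian | poly(log m, 1/δ) + O(log n) |

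The seed of O'Donnell, Servedio and Tan [OST] exceeds δ⁻². So none of the Boolean generators is nontrivial when m ≥ n and δ ≤ 1/√n. The polynomial dependence on 1/δ is built into the mollifier method, which discards a boundary layer of measure δ.

There is a matching gap in circuit complexity. An OR∘AND∘THR circuit computes a union of polytopes. Hansen and Podolskii [HP] connected such circuits with max-plus threshold functions. Superpolynomial lower bounds are known for functions in large classes such as NEXP [Wi]. To my knowledge, none was known for a function in P, even when the bottom gates have polynomial weights (MAJ gates).

### Results

**Theorem 1.** Let L = log(nm/δ). There is an explicit generator that δ-fools all m-polytopes over {±1}ⁿ with seed length
$$L^{O(1)}\,2^{O(\sqrt{\log m\,\log L})}.$$
For each 0 < ε < 1 this is at most $m^{\varepsilon}L^{O(1/\varepsilon)}$. For polytopes of weight W, the bound also holds with log(nW) in place of log m, taking L = log(nmW/δ).

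For m = poly(n) and $\delta=2^{-n^{o(1)}}$ the seed length is $n^{o(1)}$. Hence the fraction of feasible points of a 0/1 integer program with poly(n) constraints can be computed to this additive accuracy in deterministic time $2^{n^{o(1)}}$.

Let IP be inner product modulo 2 on n bits, with n even.

**Theorem 2.** Every OR∘AND∘THR or AND∘OR∘THR circuit for IP has $n^{\Omega(\log n/\log\log n)}$ gates. If the weights, or the fan-ins of the middle gates, are at most poly(n), it has $2^{n^{\Omega(1)}}$ gates.

**Theorem 3.** There are r, T, 1/λ ≤ polylog(m/δ) with the following property. Let $Z_1,\dots,Z_T\in\mathbb R^n$ be independent, each having the moments of γ up to degree r. Then every m-polytope K satisfies
$$\Big|\Pr\Big[\sum_{i=1}^T\sqrt{\lambda(1-\lambda)^{i-1}}\,Z_i\in K\Big]-\gamma(K)\Big|\le\delta .$$
Consequently, an explicit generator δ-fools m-polytopes under γ with seed length polylog(m/δ)·log n.

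I do not obtain a fully polylogarithmic seed on the cube, and for constant δ the bound of [OST] remains better than Theorem 1.

### Method

Nazarov's inequality [Na], used in [HKM], says that a random point is unlikely to be near a facet. We show that it is extremely unlikely to be near many independent facets at once (Theorems 5 and 10). After a random restriction, membership in K can therefore be decided by reading a few linear forms and, on the cube, evaluating a CNF. So the boundary layer need not be discarded.

## 2. Tools and a counting lemma

We use the following known facts.

* **Chernoff.** A sum of independent [0,1]-valued variables with mean at least a is at most a/2 with probability at most $e^{-a/8}$.
* **Erdős [Er].** If $|a_1|,\dots,|a_M|>t$, a uniformly random subset sum lies in a given interval of length t with probability at most $M^{-1/2}$.
* **Hanson–Wright [RV].** If P is an orthogonal projection of rank r and z, z″ are independent uniform sign vectors, then $\Pr[|P(z-z'')|^2\le r]\le 2e^{-cr}$.
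* **Padded decomposition [Bar, FRT].** Take a pseudometric space with at most $e^\ell$ points, ℓ ≥ 1, and let D > 0. There is a random family of disjoint clusters, of diameter less than D and at mutual distance at least $D/(C_0\ell)$, that covers each point with probability at least 1/2. Here $C_0$ is absolute.
* **Bazzi and Razborov [Baz, Ra].** For a CNF φ with t clauses there are polynomials $q_-\le\varphi\le q_+$ of degree $O(\log^2(t/\varepsilon))$ with $\mathbb E(q_+-q_-)\le\varepsilon$.
* **Nisan [Ni].** Read-once branching programs of width w are ε-fooled with seed length O(log n·log(nw/ε)).
* **Lindsey.** On k pairs of bits, $(-1)^{\rm IP}$ has correlation at most $2^{-k/2}$ with every rectangle.

Nazarov's proof uses the disjointness of the normal cones of a convex set. The next lemma is an approximate form of this idea that also works on the cube.

**Lemma 4.** Let π be a probability measure on ℝⁿ. Let 𝓕 be a set of at most $e^\ell$ affine functions that are nonnegative on K, with a pseudometric ϱ. Let $(X_f)_{f\in\mathcal F}$ be jointly distributed random points, and put
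$$\Gamma(f,g)=(f-g)(X_f)-(f-g)(X_g).$$
Suppose that:

(a) Γ(f,g) ≥ 0 always;

(b) $\Pr[\Gamma(f,g)\le2]\le e^{-2\ell}$ whenever $\varrho(f,g)\ge D/(C_0\ell)$;

(c) $\pi(E)\le e^2\Pr[X_f\in E]+e^{-\ell}$ for all f and all events E.

Let B be the set of x ∈ K at which some Q members of 𝓕, pairwise at distance at least D, all take values at most 1. Then π(B) ≤ 32/Q.

*Proof.* Fix a family of clusters as above. For f in a cluster, let $T_f$ be the set of x ∈ K such that f(x) ≤ 1 and f is the smallest member of its cluster at x. Break ties by a fixed order.

Suppose f ≠ g, $X_f\in T_f$ and $X_g\in T_g$. If f and g share a cluster, minimality and tie-breaking give Γ(f,g) < 0, contradicting (a). If they do not, nonnegativity on K gives Γ(f,g) ≤ 2, which has probability at most $e^{-2\ell}$.

Since $k\le1+\binom k2$, the expected number of f with $X_f\in T_f$ is at most 2. By (c), $\sum_f\pi(T_f)\le2e^2+1<16$.

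On the other hand, the Q functions belonging to a point x ∈ B never share a cluster. So on average over the clustering, x lies in at least Q/2 of the sets $T_f$. ∎

## 3. Few independent constraints are tight on the cube

Let K have weight W. We may assume that all $\theta_j\in\mathbb Z+\frac12$. Let L ≥ log(nmW/δ) be an integer exceeding a large absolute constant, and let h = log min(m, nW).

A *scale* is a number in $\{1,2,4,\dots,2^{L+1}\}$. A *pair* (j,σ) consists of a constraint and a scale, so there are at most 2Lm pairs. The pair is *tight at x* if $0\le s_j(x)\le\sigma$. A sequence of pairs is tight if each of its members is.

Put $\nu(u)=\sum_i\min(1,u_i^2)$. An *N-ladder* is a sequence of pairs $(j_t,\sigma_t)$ such that, for every t,
$$\nu\big((w_{j_t}-v)/\sigma_t\big)\ge N\quad\text{for all }v\in\operatorname{span}(w_{j_1},\dots,w_{j_{t-1}}).$$

**Theorem 5.** There are $d,N\le L^{O(1)}2^{O(\sqrt{h\log L})}$, depending only on L and h, such that
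$$\mu\{x\in K:\text{ some $N$-ladder of length $d$ is tight at }x\}\le\delta .$$

We take
$$R=\Big\lceil\sqrt{h/\log L}\Big\rceil,\qquad d=(3L)^{R+4},\qquad M=\big\lceil9(4L2^h)^{2/R}\big\rceil,$$
$$\alpha=d^{-2},\qquad \zeta=\frac1{8dM},\qquad T=(dM)^{20},\qquad N=d^4T .$$
Note that R ≤ L. The vectors in a ladder are linearly independent, so we may assume d ≤ n.

The proof studies random moves that preserve a few chosen constraints. If these moves change the ladder's constraints in many independent ways, Lemma 4 applies. Otherwise, preserving a few more constraints shrinks all the changes by a factor M. If this happens R times, some constraint fluctuates at R separated scales, and it is then very unlikely to be tight.

### Step 1: blocks and moves

*There is a partition $S_1,\dots,S_T$ of [n] with the following property. For every N-ladder of length d, after restriction to any block, each $w_{j_t}/\sigma_t$ is at distance at least d from the span of its predecessors.*

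To see this, assign coordinates to blocks independently and uniformly. On a block, the coefficients of the closest point of the span can be chosen as a function of the restricted Gram matrix of $w_{j_1},\dots,w_{j_t}$. That matrix has at most $(2nW^2+1)^{d^2}$ possible values.

Fix one of these coefficient vectors, and let v be the resulting combination. By Chernoff, a given block contributes at least $N/2T\ge d^2$ to $\nu((w_{j_t}-v)/\sigma_t)$, except with probability $e^{-d^4/8}$. There are $2^{O(Ld^2)}$ choices of ladder, t, Gram matrix and block, so a union bound applies.

Fix such a partition. Let ω = (i,z) consist of a uniform i ∈ [T] and a uniform $z\in\{\pm1\}^{S_i}$. For J ⊆ [m], the *J-class* of ω is specified by i and the values $w_j\cdot z$ for j ∈ J. Here the inner products are taken over $S_i$.

A *J-move* is a pair (ω,ω′) with ω′ = (i,z′) uniform in the J-class of ω. This pair is exchangeable. Write $\Delta_j=w_j\cdot(z-z')$.

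**Claim A.** If $|J|\le(3L)^R$, then for every N-ladder of length d, a J-move satisfies
$$\Pr\big[|\Delta_{j_t}|\le\sigma_t\text{ for all }t\big]<\tfrac12 .$$

*Proof.* Fix a block, and let U be the matrix of restricted rows $w_{j_t}/\sigma_t$. Its d singular values have product at least $d^d$, and each is at most $nW\le2^L$. So at least d/L of them are at least d/2. Let P project onto the corresponding right singular vectors.

If $\|U(z-z'')\|_\infty\le2$, then $|P(z-z'')|\le4/\sqrt d\le1$. By Hanson–Wright, applied to two independent samples, Uz lies in any given axis-parallel cube of side 2 with probability at most $2e^{-c'd/L}$.

Conditioning on a class of probability q multiplies this bound by at most 1/q. Averaging over classes therefore multiplies it by at most the number of classes, which is at most $2^{2L|J|}$. The product is less than 1/2 because $d/L=81L^3(3L)^R$. ∎

### Step 2: constraints with many scales are rarely tight

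Call (j,σ) *J-rare* if
$$\mu\big(F\cap\{w_j\cdot x\in I\}\big)\le\frac{\mu(F)}{4L2^h}+e^{-d}$$
for every interval I of length σ and every event F determined by the J-classes of the T blocks of x.

**Claim B.** Let $J_0\subseteq\dots\subseteq J_{R-1}$. Let $\tau_0,\dots,\tau_{R-1}$ satisfy $\tau_{k+1}\le\tau_k/2M$ and $\tau_{R-1}\ge2\sigma$. Suppose that for each k, a $J_k$-move has $|\Delta_j|\in(\tau_k/2,\tau_k]$ with probability at least α. Then (j,σ) is $J_0$-rare.

*Proof.* Sample a uniform x as follows. Each block independently chooses a uniform k and a $J_k$-move (z,z′) on that block. A fair coin then selects z or z′. The event F does not depend on the coins.

Call a block *k-good* if it chose k and has $|\Delta_j|\in(\tau_k/2,\tau_k]$. Except with probability $Re^{-\alpha T/8R}\le e^{-d}$, there are at least M k-good blocks for every k. Keep M of them for each k, and fix all the other coins.

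Reveal the remaining coins in the order k = 0, 1, …, R−1. The groups after k change $w_j\cdot x$ within a range of length at most $M\sum_{k'>k}\tau_{k'}\le\tau_k$. So, given the earlier groups, the event $w_j\cdot x\in I$ confines the contribution of group k to an interval of length $3\tau_k/2$. By Erdős's bound this has probability at most $3/\sqrt M$. Finally, $(3/\sqrt M)^R\le1/(4L2^h)$. ∎

**Claim C.** Outside a set of measure δ/2, every x has a set $J_0$ with $|J_0|\le L+2$ such that no pair tight at x is $J_0$-rare.

*Proof.* If $2^h=nW$, no pair is rare, because $w_j\cdot x$ has an atom of mass at least 1/(2nW+1).

Suppose $2^h=m$. Start with J empty. While some tight pair is J-rare, add its constraint to J. If this lasts L+3 steps, then x is tight for a sequence of L+3 pairs, each rare with respect to its predecessors.

Tightness of the predecessors is determined by their classes. So a fixed such sequence is tight with probability at most $(4Lm)^{-(L+3)}+2e^{-d}$. Summing over at most $(2Lm)^{L+3}$ sequences gives at most δ/2. ∎

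### Step 3: independent changes are rare

For J with $|J|+1\le(3L)^R$, put k(J) = 2L(|J|+1). Call a sequence of k(J) pairs $(j_a,\tau_a)$ *J-independent* if there is an event G for the J-move, symmetric in ω and ω′, such that:

* $|\Delta_{j_a}|\le\tau_a$ on G for all a;
* each variable $1_G\Delta_{j_a}/\tau_a$ is at L²-distance at least ζ from the span of its predecessors.

**Claim D.** Outside a set of measure δ/2, no x ∈ K has a tight J-independent sequence for any such J.

*Proof.* Fix J. We apply Lemma 4 to the functions
$$f=\frac1d\sum_{(j,\tau)\in I}\frac{s_j}{\tau},$$
where I ranges over sets of at most k(J) pairs. There are at most $e^d$ of them, so take ℓ = d.

Let $a_f$ be the increase in f when z is replaced by z′. Let [a] denote a clipped to [0,1], and define $\varrho(f,g)=\|[a_f]-[a_g]\|_{L^2}$.

The subsets of a tight J-independent sequence give $Q=2^{k(J)}$ functions with f(x) ≤ 1. Any two of them satisfy $\|1_G(a_f-a_g)\|_{L^2}\ge\zeta/d$, as one sees from the last index where the subsets differ. On G we have $a_f=[a_f]-[-a_f]$, and exchanging ω with ω′ negates $a_f$. Hence $\varrho(f,g)\ge D:=\zeta/2d$.

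We now construct the points $X_f$. Put $\rho=(2dT)^{-1/2}$. Independently for each block i, sample a J-move $(z_i,z_i')$ on that block, with increments $a_{f,i}$. Also sample an independent threshold $r_i$, which is uniform on (0,1) with probability ρ and is +∞ otherwise. On block i, let $X_f$ equal $z_i'$ if $a_{f,i}>r_i$, and $z_i$ otherwise. Then
$$\Gamma(f,g)=\sum_i(a_{f,i}-a_{g,i})\big(1[a_{f,i}>r_i]-1[a_{g,i}>r_i]\big).$$
Every term is nonnegative, which proves (a).

The ith term is at least $|[a_{f,i}]-[a_{g,i}]|$ times the indicator that $r_i$ lies between these two clipped values. These lower bounds are independent, lie in [0,1], and have total mean $\rho T\varrho(f,g)^2$. When $\varrho(f,g)\ge D/(C_0d)$, this mean is at least 16d by the choice of T. Chernoff gives (b).

Both $z_i$ and $z_i'$ are uniform. So $X_f$ has density $\prod_i(1+\psi_i)$ with respect to μ, where $\psi_i$ depends only on block i, has mean zero, and satisfies $|\psi_i|\le\rho$. The logarithm of this density is at least $\sum_i\psi_i-\rho^2T$. By Hoeffding's inequality, $\mu\{\sum_i\psi_i<-1\}\le e^{-d}$. This proves (c).

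Summing the bound of Lemma 4 over J gives $\sum_{t\ge0}m^t\cdot32\cdot2^{-2L(t+1)}\le\delta/2$. ∎

### Step 4: proof of Theorem 5

Let x ∈ K avoid the exceptional sets of Claims C and D. Suppose that an N-ladder $(j_t,\sigma_t)_{t\le d}$ is tight at x. We derive a contradiction.

Put β = 3Ldα, so that $\sqrt\beta\le1/8R$. For k = 0, …, R−1 we construct increasing sets $J_k$, and sets $E_k$ of discarded points ω, such that
$$|J_k|+1\le(3L)^{k+1},\qquad\Pr[\omega\in E_k]\le k\sqrt\beta .$$
Take $J_0$ from Claim C and $E_0=\emptyset$.

*Choosing scales.* At stage k, consider a $J_k$-move. Let $\tau_t^k$ be the largest scale $\tau>\sigma_t$ with
$$\Pr\big[\omega,\omega'\notin E_k,\ |\Delta_{j_t}|\in(\tau/2,\tau]\big]\ge\alpha .$$
Call t *active* if such a scale exists. Otherwise put $\tau_t^k=\sigma_t$.

Let G be the event that $\omega,\omega'\notin E_k$ and $|\Delta_{j_t}|\le\tau_t^k$ for all t. Summing over t and over larger scales gives
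$$\Pr[\omega,\omega'\notin E_k\text{ and }G\text{ fails}]\le2Ld\alpha. \tag{1}$$
Thus Pr[G] ≥ 1/2, and Claim A shows that some t is active.

*Adding constraints.* Put $D_t=1_G\Delta_{j_t}/\tau_t^k$. Greedily select indices t for which $D_t$ is at L²-distance at least ζ from the span of those already selected. The pairs $(j_t,\tau_t^k)$ are tight at x. By Claim D, the selection stops at a set I with $|I|<k(J_k)$. Put $J_{k+1}=J_k\cup\{j_a:a\in I\}$, which satisfies the size bound.

For every t there are coefficients with $\|D_t-\sum_{a\in I}\lambda_{ta}D_a\|_{L^2}\le\zeta$. Define
$$Z_t(\omega)=\frac{w_{j_t}\cdot z}{\tau_t^k}-\sum_{a\in I}\lambda_{ta}\frac{w_{j_a}\cdot z}{\tau_a^k}.$$
Call ω and ω′ *far* if $|Z_t(\omega)-Z_t(\omega')|>\zeta d$ for some t. By (1) and Markov's inequality,
$$\Pr[\omega,\omega'\notin E_k\text{ and they are far}]\le2Ld\alpha+d\alpha\le\beta .$$

*Discarding points.* Consider a $J_k$-class in which a fraction q > 0 lies outside $E_k$, and in which the last event has conditional probability b. By averaging, it contains some $\omega^*\notin E_k$ such that the points outside $E_k$ that are far from $\omega^*$ form at most a fraction $\min(q,b/q)\le\sqrt b$ of the class.

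Add these points to $E_k$, in every class, to form $E_{k+1}$. By Jensen's inequality, the added probability is at most $\sqrt\beta$.

*The scales shrink.* Take a $J_{k+1}$-move with both ends outside $E_{k+1}$. Neither end is far from their common $\omega^*$, and $\Delta_{j_a}=0$ for a ∈ I. Therefore
$$|\Delta_{j_t}|=\tau_t^k\,|Z_t(\omega)-Z_t(\omega')|\le2\zeta d\,\tau_t^k=\tau_t^k/4M .$$
So if t is active at stage k+1, then $\tau_t^{k+1}\le\tau_t^k/2M$, and t was also active at stage k.

Some t is active at stage R−1, and hence at every stage. By Claim B, the tight pair $(j_t,\sigma_t)$ is $J_0$-rare. This contradicts the choice of $J_0$. ∎

## 4. A switching lemma, and Theorems 1 and 2

We first reduce to bounded weights. The proof uses dissociated sets, as in inverse Littlewood–Offord theory [TV].

**Lemma 6.** For every halfspace H over {±1}ⁿ there are halfspaces $H^-\subseteq H\subseteq H^+$ of weight $2^{O(\log^2(n/\varepsilon))}$ with $\mu(H^+\setminus H^-)\le\varepsilon$.

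*Proof.* Write H = {w·x ≤ θ}, and let r = ⌈log((2n+1)/ε)⌉. For I ⊆ [n], let sep(I) be the minimum of $|\sum_{i\in I}c_iw_i|$ over nonzero $c\in\{0,\pm1\}^I$. Let s be the largest value of sep(I) with |I| = r, or 0 if n < r.

A maximal set $I_0$ with sep$(I_0)>s$ has fewer than r elements. By maximality, each $w_i$ is within s of a {0,±1}-combination $w_i'$ of the weights in $I_0$. The halfspaces $H^\pm=\{w'\cdot x\le\theta\pm ns\}$ sandwich H.

If s = 0, they coincide. Otherwise their difference lies in $\{|w\cdot x-\theta|\le2ns\}$. Fix the coordinates outside an r-set with separation s. The $2^r$ remaining values of w·x are at least 2s apart, so this set has measure at most $(2n+1)2^{-r}\le\varepsilon$.

Finally, each $H^\pm$ is a threshold function of fewer than r linear forms with coefficients in {0,±1}. These forms take integer values in [−n,n]. Cramer's rule, applied to the linear program expressing the threshold function with margin 1, gives integer weights of size $(rn)^{O(r)}$. ∎

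Apply Lemma 6 to every constraint with ε = δ/m. This sandwiches any m-polytope between two m-polytopes of weight $2^{O(\log^2(nm/\delta))}$ whose measures differ by at most δ. It changes L only polynomially. So it suffices to work in the setting of Section 3.

Take d and N from Theorem 5. Put r = 4Ld and a = 16r. Let p be a power of two with $1/(2Na^2)\le p\le1/(Na^2)$. In this section "poly" means poly(d,N,L), which is $L^{O(1)}2^{O(\sqrt{h\log L})}$.

Let S ⊆ [n] and y, z ∈ {±1}ⁿ be independent, with the following distributions:

* the events i ∈ S are r-wise independent, each of probability p;
* z is r-wise uniform;
* y is uniform.

Let x equal z on S and y elsewhere.

A *term* is a function of z that is the product of two factors. The first is the indicator of at most d equations $\sum_{i\in S}w_{ji}z_i=b_j$. The second is a CNF with $2^{\rm poly}$ clauses.

**Lemma 7 (switching lemma).** There are Boolean functions $F_{S,y}(z)$, each a sum of at most $2^{2Ld}$ terms, such that $\Pr[F=1,\ x\notin K]\le\delta$. If z is uniform, then also $\Pr[F=0,\ x\in K]\le2\delta$.

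*Proof.* Let J be a sequence of fewer than d constraints, and let j ∈ [m]. Let σ = σ(J,j) be the least scale such that $\nu((w_j-v)/\sigma)<N$ for some v in the span of the normals in J. The largest scale always qualifies.

Write $w_j=v+g+u$, where g consists of the entries of $w_j-v$ of magnitude at least σ/a. Then g has at most Na² nonzero entries, $\|u\|_\infty\le\sigma/a$, and $|u|^2\le N\sigma^2$. Put
$$\xi_{J,j}=\sum_{i\in S}u_iz_i,\qquad\hat s_{J,j}=s_j(x)+\xi_{J,j}.$$
For fixed S and y, the value $\hat s_{J,j}$ depends only on the values of the constraints in J and on the bits in the support of g.

Define F by the following procedure, starting from the empty sequence J.

1. Find the first j with $\hat s_{J,j}<\sigma(J,j)/4$. If there is none, accept.
2. Otherwise append j to J. Reject if |J| = d, and return to step 1 if not.

Fix an accepting sequence J and the values of its constraints. There are at most $2^{2Ld}$ choices. Each choice prescribes the outcomes of at most dm tests, and each test involves at most Na² bits. So F is a sum of terms as claimed.

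Under full independence,
$$\mathbb E\cosh(a\xi_{J,j}/\sigma)\le\exp(0.55\,pa^2N)<2.$$
Hence $\mathbb E\,\xi_{J,j}^r\le2\,r!\,(\sigma/a)^r$, and this moment is unchanged under r-wise independence. By Markov's inequality and a union bound, $|\xi_{J,j}|\le\sigma(J,j)/8$ for all J and j, except with probability $4m^d2^{-r}\le\delta$.

Assume this event. If the procedure accepts, then every $s_j(x)>0$, so x ∈ K.

If x ∈ K, each appended j has $\frac12\le s_j(x)<3\sigma/8$. Thus σ ≥ 2 and (j,σ/2) is tight. By the minimality of σ, these pairs form an N-ladder. So rejection yields a tight N-ladder of length d. For uniform z, Theorem 5 bounds the probability of this by δ. ∎

### Proof of Theorem 1

Put $\varepsilon=\delta2^{-2Ld}$. Sandwich the CNF in each term between Bazzi–Razborov polynomials with error ε. These have degree poly and Fourier coefficients of magnitude at most 2. So their Fourier ℓ₁-norm is $2^{\rm poly}$.

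A character times the indicator of the equations is a difference of two read-once branching programs of width $2(2nW+1)^d$. Let z be the coordinatewise product of an r-wise uniform string and an independent output of Nisan's generator with error $2^{-\rm poly}$. Then z fools each term within 2ε, and so fools each $F_{S,y}$ within 2δ.

Lemma 7 now gives Pr[x ∈ K] ≥ μ(K) − 5δ. The complement of K splits, according to the first violated constraint, into m disjoint m-polytopes of weight W. Applying the same bound to these gives
$$|\Pr[x\in K]-\mu(K)|\le5m\delta .$$
Sampling S and z costs poly random bits.

We iterate as in Ajtai and Wigderson [AW]. Take $t=\lceil p^{-1}\ln(n/\delta)\rceil$ independent copies of (S,z). Each coordinate receives its value from the first copy that selects it, or the value 1 if none does. Some coordinate is never selected with probability at most δ.

Fixing coordinates preserves the class of m-polytopes of weight W. A hybrid argument therefore bounds the total error by 5mtδ + δ. The seed length is poly.

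If 1/p > n, then n truly random bits already meet the claimed bound. Otherwise, replace δ by $(\delta/nm)^{C}$ for a suitable constant C. This makes the error at most the original δ and changes L by a constant factor. ∎

### Proof of Theorem 2

Let $\chi=(-1)^{\rm IP}$. Apply Lemma 7 with S fully independent and z uniform. Except with probability $e^{-p^2n/16}$, at least p²n/4 of the pairs of IP lie wholly inside S. In that case Lindsey's lemma shows that, for every y, χ has correlation at most $2^{-p^2n/8}$ with every rectangle in z.

Replace each CNF in F by its lower polynomial, at a total L¹-cost of δ. A character times the indicator of the equations is a signed sum of at most $4(2nW+1)^d$ rectangles. Hence
$$|\mathbb E[\chi1_K]|\le4\delta+e^{-p^2n/16}+2^{{\rm poly}-p^2n/8}.$$
Rescaling δ, we obtain a constant C such that
$$|\mathbb E[\chi1_K]|\le\delta\quad\text{whenever}\quad n\ge L^C2^{C\sqrt{h\log L}}. \tag{2}$$
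By Lemma 6, this also holds for arbitrary weights, with h = log m and L = log(nm/δ).

Suppose that IP or its negation is a union of t m-polytopes. One of them has measure at least 1/4t, and χ is constant on it. So the condition in (2) must fail for δ = 1/5t.

For a circuit with s gates we have t, m ≤ s. With arbitrary weights, the condition holds when log s ≤ c·log²n/log log n, for a small constant c. If W or m is at most poly(n), then h = O(log n), and the condition holds when $\log s\le n^c$. The case AND∘OR∘THR follows by negation. ∎

## 5. Gaussian space

Here log-concavity removes the loss incurred in Step 4. The key is a *relative* form of Nazarov's inequality, valid for polytopes of very small measure. Parameter names in this section are independent of those above.

Let Λ be a sufficiently large integer. Let A be a polytope with at most $e^\Lambda$ constraints and $\gamma(A)\ge e^{-\Lambda}$. Let b be the mean of γ conditioned on A. Jensen's inequality gives
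$$e^{|b|^2}\le\mathbb E[e^{b\cdot x}\mid A]\le e^{\Lambda+|b|^2/2},$$
so $|b|^2\le2\Lambda$.

Discard constraints with zero normal. Rescale the others so that $s_j(b)=1$, and write $s_j(x)=1-u_j\cdot(x-b)$. Put
$$A_t=\{x:s_j(x)\ge t\text{ for all }j\}.$$

**Lemma 8.** There is no sequence of Λ+1 of the vectors $u_j$ in which each is at distance at least 20Λ from the span of its predecessors.

*Proof.* On A, each $s_j$ is nonnegative with mean 1. So $\mathbb E[\,|u_j\cdot(x-b)|\mid A]\le2$.

Take such a sequence, of length k = Λ+1. By Markov's inequality, all k values $|u_j\cdot(x-b)|$ are at most 4k on a set of measure at least $e^{-\Lambda}/2$.

Under γ, however, each form is Gaussian with standard deviation at least 20Λ given its predecessors. So this set has measure at most $(3.2k/20\Lambda)^k\le e^{-\Lambda-1}$, a contradiction. ∎

**Lemma 9 (relative anticoncentration).** For $\eta=\Lambda^{-19}$, we have $\gamma(A_\eta)\ge\gamma(A)/2$.

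*Proof.* By Lemma 8, there is a subspace U of dimension at most Λ within distance 20Λ of every $u_j$. Let P project onto $U^\perp$. Put
$$k=2\Lambda,\quad\ell=4\Lambda^2,\quad\zeta=\Lambda^{-2},\quad\varepsilon=\Lambda^{-13},\quad\tau=\Lambda^{-16}.$$

Apply Lemma 4 to A and the functions $f=\sum_{j\in I}s_j/(k\varepsilon)$ with |I| ≤ k. Use $\varrho(f,g)=|P\nabla(f-g)|$ and $D=\zeta/(k\varepsilon)$. With one standard Gaussian vector Y, define
$$X_f=Y+\rho P\nabla f,\qquad\rho=\frac{\varepsilon}{20\Lambda\sqrt{2\ell}}.$$
Then $\Gamma(f,g)=\rho\,\varrho(f,g)^2$. Since $\rho(D/C_0\ell)^2=\Omega(\Lambda)>2$, conditions (a) and (b) hold. Each shift has length at most $(2\ell)^{-1/2}$. So the density of $X_f$ with respect to γ is at least $e^{-2}$ outside a set of measure $e^{-\ell}$, which is (c).

For x ∈ A, greedily select constraints with $s_j(x)\le\varepsilon$ whose normals are at distance at least ζ from the span of U and the earlier selections. If k are selected, their subsets give $2^k$ functions as in Lemma 4. This happens on a set of measure at most $32\cdot2^{-k}\le e^{-\Lambda}/4$.

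For every other x ∈ A, we obtain a subspace V ⊇ U of dimension at most 3Λ that is within ζ of every $u_j$ with $s_j(x)\le\varepsilon$. There are at most $e^\ell$ possibilities for V.

Let $u_j^V$ be the component of $u_j$ orthogonal to V. By a union bound, outside a further set of measure $e^{-\Lambda}/4$, we have $|u_j^V\cdot x|\le4\Lambda|u_j^V|$ for all V and j. In that case $|u_j^V\cdot(x-b)|\le5\Lambda|u_j^V|$.

Among the remaining points of A, a set E of measure at least $e^{-\Lambda-\ell}/2$ shares one subspace V. Define $\Phi(x)=x-\tau\operatorname{Proj}_V(x-b)$. Then
$$s_j(\Phi x)=\tau+(1-\tau)s_j(x)-\tau\,u_j^V\cdot(x-b).$$
Let x ∈ E.

* If $s_j(x)\le\varepsilon$, the last term has magnitude at most 5τΛζ ≤ τ/2.
* If $s_j(x)>\varepsilon$, it has magnitude at most 100τΛ² ≤ (1−τ)ε.

So $\Phi(E)\subseteq A_{\tau/2}$.

The affine map Φ has determinant at least 1/2, and $|\Phi x|^2\le|x|^2+\tau|b|^2\le|x|^2+1$. Therefore $\gamma(A_{\tau/2})\ge e^{-5\Lambda^2}$.

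By Prékopa's theorem [Pr] that marginals of log-concave functions are log-concave, $t\mapsto\gamma(A_t)$ is log-concave. Hence
$$\gamma(A_\eta)/\gamma(A)\ge\big(e^{-5\Lambda^2}\big)^{2\eta/\tau}=e^{-10/\Lambda}\ge\tfrac12 .\qquad∎$$

**Theorem 10.** There are $d=O(\log^2(m/\delta))$ and κ = 1/polylog(m/δ) with the following property. For every m-polytope K, the set of x ∈ K that admit $j_1,\dots,j_d$ with
$$s_{j_t}(x)<\kappa\cdot\operatorname{dist}\big(w_{j_t},\operatorname{span}(w_{j_1},\dots,w_{j_{t-1}})\big)\quad\text{for all }t$$
has Gaussian measure at most δ.

*Proof.* We ignore null sets. Let H = ⌈log(2/δ)⌉. Choose a sufficiently large $\Lambda=O(\log^2(m/\delta))$ with $(m+H)^{H+1}e^{-\Lambda}\le\delta/2$.

Build a tree of polytopes with root K. Expand a node A if its depth is less than H and $\gamma(A)\ge e^{-\Lambda}$. Its children partition $A\setminus A_\eta$ according to the first violated constraint of $A_\eta$.

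A child is obtained by tightening some constraints and adding one. So every node has at most m+H constraints, and there are at most $(m+H)^{H+1}$ nodes. The nodes of measure less than $e^{-\Lambda}$ have total measure at most δ/2. By Lemma 9, so do the nodes at depth H. Thus all of K, except for measure δ, is covered by the sets $A_\eta$ of expanded nodes.

Let $x\in A_\eta$ for such a node, with mean b. Each original constraint $s_j$ has a tightened version $s_j^A\le s_j$ in A, with the same normal. Hence $s_j(x)\ge\eta\,s_j^A(b)$. With κ = η/20Λ and d = Λ+1, a sequence as in the statement would contradict Lemma 8 for the vectors $u_j=w_j/s_j^A(b)$. ∎

### Proof of Theorem 3

Take d and κ from Theorem 10, and set
$$r=4d\lceil\log(m/\delta)\rceil,\qquad a=\frac{\kappa}{\sqrt{32r}},\qquad\lambda=\frac{a^2}{12d}.$$

*One replacement.* Let Z have the moments of γ up to degree r, and let Y be an independent standard Gaussian. We show that
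$$\big|\Pr[\sqrt{1-\lambda}\,Y+\sqrt\lambda\,Z\in K]-\gamma(K)\big|\le4m\delta. \tag{3}$$

Write this random point as x = y + ξ. Here $\xi=aY'+\sqrt\lambda Z$ with Y′ standard Gaussian, and y is an independent centered Gaussian with covariance (1−λ−a²)I.

Let $w_j^J$ be the component of $w_j$ orthogonal to the normals in J. Run the procedure of Lemma 7 with the test
$$s_j(x)+w_j^J\cdot\xi<\kappa|w_j^J|/2 .$$
By Markov's inequality for the rth moment, $|w_j^J\cdot\xi|\le\kappa|w_j^J|/2$ for all J and j, except with probability $2m^d2^{-r}\le\delta$. On this event, acceptance implies x ∈ K, and rejection of a point of K produces a sequence as in Theorem 10.

Fix y. The event of accepting with a given sequence J depends only on the projection of ξ onto the span of the normals in J. This span has dimension at most d. Let φ(u) be the probability of the event over Y′, as a function of the projection u of $\sqrt\lambda Z$.

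Differentiating the Gaussian density shows that the rth derivative of φ in any unit direction has magnitude at most $\sqrt{r!}/a^r$. So the Taylor remainder after degree r−1 has expected magnitude at most
$$\frac{\mathbb E|u|^r}{a^r\sqrt{r!}}\le\frac{(\lambda dr)^{r/2}}{a^r\sqrt{r!}}\le2^{-r}.$$
The Taylor polynomial has the same expectation for Z as for a true Gaussian. Summing over J, the two acceptance probabilities differ by at most δ.

For Gaussian Z, Theorem 10 shows that the acceptance probability is at least γ(K) − 2δ. Hence Pr[x ∈ K] ≥ γ(K) − 4δ in general.

The complement of K splits into m sets according to the first violated constraint. Each is an increasing union of m-polytopes. Applying the lower bound to these sets proves (3).

*Iteration.* We iterate as in Kane's generator [Ka]. Put
$$X_t=\sum_{i\le t}\sqrt{\lambda(1-\lambda)^{i-1}}\,Z_i+(1-\lambda)^{t/2}Y .$$
Polytopes are preserved by translation and scaling. Conditioning on $Z_1,\dots,Z_{t-1}$ and applying (3) shows that each step changes $\Pr[X_t\in K]$ by at most 4mδ.

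Take unit normals and $T=\lceil C\lambda^{-1}\log(m/\delta)\rceil$. With probability at least 1−δ, the last summand of $X_T$ changes every slack by at most δ/m. Shifting all thresholds by δ/m changes γ(K) by at most δ. So we may drop that summand, and the total error is O(mTδ). Replacing δ by $(\delta/m)^{O(1)}$ proves the invariance principle.

*The generator.* Let each $Z_i$ have r-wise independent Gaussian coordinates. Obtain them by applying the Gaussian quantile function to uniform numbers whose first B bits are r-wise independent across coordinates and whose remaining bits are independent.

Round each uniform number to the midpoint of its dyadic interval of length $2^{-B}$. This changes a coordinate by $O(2^{-B/2})$, except with probability $O(2^{-B/2})$. For B = O(log(nm/δ)), shifting thresholds as above shows that the rounding costs O(δ).

The rounded vectors use O(TrB) = polylog(m/δ)·log n random bits. ∎
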